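\documentclass[letterpaper,twocolumn,twoside]{IEEEtran}
\usepackage{amssymb,amsmath,cite}

\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Exp}{\mathbf{E}}
\newcommand{\Perr}{p_{\rm err}}
\newcommand{\tr}{\mathop{\mathrm{tr}}}
\newcommand{\xbf}{\mathbf{x}}
\newcommand{\vbf}{\mathbf{v}}
\newcommand{\zbf}{\mathbf{z}}
\newcommand{\hbf}{\mathbf{h}}
\newcommand{\Abf}{\mathbf{A}}
\newcommand{\Jbf}{\mathbf{J}}
\newcommand{\Rbf}{\mathbf{R}}
\newcommand{\Ubf}{\mathbf{U}}
\newcommand{\Vbf}{\mathbf{V}}

\begin{document}

\title{Attaining the Holevo Capacity of Optical Channels by Sequential Support Detection}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper addresses the open problem of reaching the Holevo capacity of an optical channel with a structured receiver of polynomial size. We describe a code that carries information only in the positions of \emph{holes}, which are modes left without signal. The receiver detects a batch of holes, projects them out, and repeats. It consists of polynomially many beam splitters, nondestructive photon counters and reversible logic gates. For every signal energy and every level of thermal noise, the gap to capacity at block length $n$ is $O(n^{-1/6}\log n)$. For the pure-loss channel the gap is $O(n^{-1/2}\log^{3/2}n)$. Up to the logarithmic factor, no receiver of any size does better with coherent-state codewords of the same maximum energy.
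\end{abstract}

\section{Introduction}

Optical fibers, free-space links and linear amplifiers share one quantum model. Laser light is sent in $n$ modes, and the receiver obtains the state
\begin{equation}\label{eq:model}
 \rho_N(\xbf) \ = \ \Exp\,|\xbf+\zbf\rangle\langle\xbf+\zbf|,
 \qquad \zbf\sim\mathcal{CN}(0,NI_n).
\end{equation}
Here $|\vbf\rangle$ is the coherent state with amplitudes $\vbf$, the vector $\xbf\in\C^n$ is the codeword after loss or gain, and $N\geq0$ is the mean number of noise photons per mode. The case $N=0$ is the \emph{pure-loss} channel. With $S$ received signal photons per mode, the capacity in nats is \cite{GiovannettiPure,GiovannettiThermal}
\begin{equation}\label{eq:cap}
 C \ = \ g(N+S)-g(N),
\end{equation}
where $g(u)=(1+u)\log(1+u)-u\log u$.

The coding theorem behind (\ref{eq:cap}) uses an abstract joint measurement on all $n$ modes. Guha \cite{Guha} asked for a structured optical receiver that approaches this rate. The receiver of Wilde, Guha, Tan and Lloyd \cite{WGTL} does so when $N=0$, but it performs exponentially many tests. Polar codes reach (\ref{eq:cap}) with an efficient encoder, and Lacerda, Renes and Scholz \cite{LRS} left the construction of an efficient decoder as an open problem.

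We construct a receiver that is both structured and efficient, using an idea from sparse signal recovery. The sequential orthogonal matching pursuit (SequOMP) algorithm of Fletcher, Rangan and Goyal \cite{FRG} detects a support in one pass and continues in the orthogonal complement of what it has found. It never estimates an amplitude, and it performs best when the conditional powers of the components are matched to the detection order.

This suits a quantum receiver, for which measuring an amplitude disturbs the state. Our main change is to detect the \emph{zeros} of the signal. In a random basis, a mode that carries signal looks thermal with mean $N+s$, where $s$ is its conditional power. A mode without signal is thermal with mean $N$. These two states commute, so counting photons is the best way to tell them apart. As zeros are projected out, the signal energy is confined to fewer modes and $s$ rises. Along this power profile the information in the zeros adds up to (\ref{eq:cap}).

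We call the resulting receiver \emph{sequential hole pursuit} (SHP), and we prove the following:
\begin{itemize}
\item For all $S$ and $N$, SHP operates within $\epsilon$ of capacity with block length and size polynomial in $1/\epsilon$.
\item For $N=0$, block length $O(\epsilon^{-2}\log^3(1/\epsilon))$ suffices, and the counters need only distinguish vacuum from non-vacuum. The exponent 2 is optimal for the codes defined in Section~\ref{sec:form}.
\item SHP uses no squeezing, no local oscillator and no absolute phase reference.
\end{itemize}
These are statements about ideal components. In particular, the logic gates must preserve quantum coherence, and we do not claim that SHP can be built with present hardware.

\subsection{Related Work}

Three ingredients come from \cite{FRG}: one-pass detection with projection, the use of a power profile, and an analysis in which the estimated projections are replaced by the true ones. Sparse superposition codes \cite{JosephBarron} use related ideas on the classical Gaussian channel.

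Sequential measurements were shown to attain the Holevo bound by Giovannetti, Lloyd and Maccone \cite{GLM}. We control the disturbance they cause with an inequality of Sen \cite{Sen}. Running a classical decoder coherently is a known technique; see, for example, \cite{RDR}. Our stage codes are multilevel \cite{Imai} polar codes \cite{Arikan}, and random tree codes with a list decoder like that of coded compressed sensing \cite{ACN}. The comparison of a spherical distribution with a Gaussian one follows Diaconis and Freedman \cite{DF}.

The closest recent result is due to Mandal, Piveteau, Pfister and Renes \cite{MPPR}, who efficiently attain the \emph{quantum} capacity of the pure-loss channel. Their scheme decodes channels whose outputs commute or are heralded mixtures of pure states. For $N>0$ the states (\ref{eq:model}) are of neither kind. To our knowledge, the hole code is new, as is the resulting reduction of (\ref{eq:model}) to classical photon-counting channels.

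\subsection{Paper Organization}

Section~\ref{sec:form} specifies the codes and the receiver components, and Section~\ref{sec:known} compares earlier receivers. Section~\ref{sec:shp} presents SHP and states the results. A numerical illustration and conclusions follow in Sections~\ref{sec:num} and~\ref{sec:concl}. All proofs are in the Appendix.

\section{Problem Formulation}\label{sec:form}

A \emph{code} of length $n$ and rate $R$ is a list of $e^{nR}$ vectors $\xbf\in\C^n$ with $\|\xbf\|^2\leq nS$. The message is uniform, the receiver is given (\ref{eq:model}), and $\Perr$ is the probability that it outputs the wrong message. Logarithms are natural unless a base is shown. The model covers thermal attenuators, amplifiers and additive-noise channels, since the gain can be absorbed into $\xbf$.

Our receivers are built from three kinds of components.
\begin{enumerate}
\item \emph{Beam splitters and phase shifters}, whose settings may depend on earlier measurement outcomes.
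\item \emph{Nondestructive counters}. For a cutoff $K\geq1$, a counter acts on a mode with $k$ photons and a register of qubits by
\[
 |k\rangle|b\rangle\ \mapsto\ |k\rangle\,|b\oplus\min(k,K)\rangle .
\]
For $K=1$ this is a single-mode vacuum-or-not test \cite{WGTL,OPJ} whose result is kept in a qubit.
\item \emph{Reversible logic}: NOT, CNOT and Toffoli gates on qubits that are initialized to 0 and measured in the computational basis.
\end{enumerate}
The \emph{size} of a receiver is the number of uses of these components plus the time of its classical control.

\begin{definition}\label{def:eff}
A family of codes and receivers \emph{attains capacity efficiently} if, for each $\epsilon\in(0,1)$, it has a member with $R\geq C-\epsilon$ and $\Perr\leq\epsilon$ whose length, encoding time and receiver size are bounded by a polynomial in $1/\epsilon$.
\end{definition}

In statements about computation, $S>0$ and $N\geq0$ are fixed rational numbers.

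We use two standard facts. First, any $n\times n$ unitary matrix $\Vbf$ is realized by an interferometer with $O(n^2)$ beam splitters and phase shifters \cite{Reck}. Its action $\Gamma(\Vbf)$ sends $|\vbf\rangle$ to $|\Vbf\vbf\rangle$, so
\begin{equation}\label{eq:cov}
 \Gamma(\Vbf)\rho_N(\xbf)\Gamma(\Vbf)^\dagger \ = \ \rho_N(\Vbf\xbf).
\end{equation}
Second, the photon numbers in $|\vbf\rangle$ are independent Poisson variables with means $|v_j|^2$. If $v_j\sim\mathcal{CN}(0,u)$, the photon number of mode $j$ therefore has the geometric law
\begin{equation}\label{eq:geo}
 P_u(k) \ = \ \frac{u^k}{(1+u)^{k+1}},\qquad k=0,1,\ldots
\end{equation}
This law has mean $u$ and entropy $g(u)$.

\section{Known Receivers}\label{sec:known}

Table~\ref{table:summary} compares the receivers reviewed here with SHP.

\begin{table*}
\centering
\renewcommand{\arraystretch}{1.35}
\begin{tabular}{|l||c|c|c|}
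\hline
Receiver & Noise & Gap to capacity & Size \\ \hline\hline
Gaussian receivers \cite{TakeokaGuha} & $N\geq0$ & positive constant & polynomial \\ \hline
Sequential codeword tests \cite{WGTL} & $N=0$ & tends to zero & exponential \\ \hline
Polar codes, quantum successive cancellation \cite{LRS} & $N\geq0$ & tends to zero & no efficient circuit given \\ \hline
Phase-shift keying, quantum message passing \cite{Renes,PiveteauRenes,MandalPfister} & $N=0$ & positive constant & polynomial \\ \hline
{\bf SHP (Theorem~\ref{thm:thermal})} & $N\geq0$ & $O(n^{-1/6}\log n)$ & polynomial \\ \hline
{\bf SHP (Theorem~\ref{thm:pure})} & $N=0$ & $O(n^{-1/2}\log^{3/2}n)$ & polynomial \\ \hline
Lower bound (Proposition~\ref{prop:conv}) & $N=0$ & $\Omega(n^{-1/2})$ & unrestricted \\ \hline
\end{tabular}
\vspace{2mm}
\caption{Gap to (\ref{eq:cap}) and receiver size at block length $n$, for fixed $S$ and $N$.}
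\label{table:summary}
\end{table*}

\subsection{Gaussian and Single-Mode Detection}

Heterodyne detection attains $\log(1+S/(1+N))$, and homodyne detection attains $\frac12\log(1+4S/(1+2N))$. With coherent-state inputs, general Gaussian receivers do not improve on time sharing between the two \cite{TakeokaGuha}. Likewise, adaptive passive interferometers followed by destructive single-mode measurements give no higher rate than separate measurements of the modes \cite{RMG}.

\subsection{Sequential Codeword Tests}

The receiver of \cite{WGTL} subtracts a candidate codeword by a displacement and tests nondestructively whether all modes are in the vacuum. If they are not, it undoes the displacement and tries the next candidate. This takes on the order of $e^{nR}$ tests.

Concatenating a short code of this kind with a classical outer code makes the size polynomial in $n$ for each fixed gap $\epsilon$. However, the inner length must grow as $\epsilon$ shrinks (Proposition~\ref{prop:conv}), so the number of tests is exponential in a power of $1/\epsilon$. This is why Definition~\ref{def:eff} is stated in terms of $\epsilon$.

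\subsection{Polar Codes and Quantum Message Passing}

Guha and Wilde \cite{GuhaWilde} applied polar codes to binary phase-shift keying and raised the question of an optical realization of the decoder. The constellations of \cite{LRS} extend the coding result to all $S$ and $N$. Belief propagation with quantum messages \cite{Renes,PiveteauRenes,MandalPfister} gives decoders for symmetric pure-state channels, including phase-shift keying with $N=0$. The Holevo information of that modulation is below $g(S)$ for every $S>0$.

\section{Sequential Hole Pursuit}\label{sec:shp}

\subsection{The Hole Code}

Fix $M=2^q\geq2$ with $2M^2\leq n$. The code has $L$ stages. Stage $\ell$ acts on $d_\ell$ modes and places $T_\ell$ holes among them. Start with $d_1=n$. As long as $d_\ell\geq n/M$, let $T_\ell$ be the power of two with
\begin{equation}\label{eq:T}
 \frac{d_\ell}{4M} \ < \ T_\ell \ \leq \ \frac{d_\ell}{2M},
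\end{equation}
and set $d_{\ell+1}=d_\ell-T_\ell$. Thus $d_{L+1}<n/M\leq d_L$. Since $d_L\leq ne^{-(L-1)/(4M)}$, we have
\begin{equation}\label{eq:L}
 L \ \leq \ 4M\log M+1 .
\end{equation}

Divide the first $T_\ell M$ coordinates of $\C^{d_\ell}$ into $T_\ell$ sections of length $M$, and label the positions in each section by $\F_2^q$. A \emph{hole pattern} $\hbf\in(\F_2^q)^{T_\ell}$ selects one position per section. Let $\Jbf_\ell(\hbf):\C^{d_{\ell+1}}\to\C^{d_\ell}$ be the isometry that puts zeros in these positions and fills the others in order with the entries of its argument.

The message is split into parts $w_\ell\in\{0,1\}^{B_\ell}$, and a \emph{stage encoder} $\phi_\ell$ maps $w_\ell$ to a hole pattern $\hbf_\ell$. Let $\Ubf_\ell$ be independent Haar-distributed unitaries on $\C^{d_{\ell+1}}$, known at both ends. The codeword is $\xbf=\vbf_1$, where
\begin{equation}\label{eq:enc}
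 \begin{aligned}
 \vbf_{L+1}&=(\sqrt{nS},0,\ldots,0),\\
 \vbf_\ell&=\Jbf_\ell(\hbf_\ell)\,\Ubf_\ell\,\vbf_{\ell+1},\qquad \ell=L,\ldots,1.
 \end{aligned}
\end{equation}
Every $\vbf_\ell$ has energy exactly $nS$. The conditional power of an entry of $\vbf_\ell$, given that it is not a hole, is
\begin{equation}\label{eq:profile}
 s_\ell \ = \ nS/d_{\ell+1}.
\end{equation}
We call $\{s_\ell\}$ the \emph{power profile}.

\subsection{Algorithm: SHP}

Let $K$ be the least positive integer with
\begin{equation}\label{eq:K}
 \bigl(N/(1+N)\bigr)^K \ \leq \ 1/M .
\end{equation}
Then $K\leq\lceil(1+N)\log M\rceil$, and $K=1$ when $N=0$. A \emph{stage decoder} is a function $f_\ell$ from $\{0,\ldots,K\}^{T_\ell M}$ to $\{0,1\}^{B_\ell}$. The receiver proceeds as follows.
\begin{enumerate}
\item Set $\ell=1$ and declare all $n$ modes active.
\item Apply counters to the first $T_\ell M$ active modes. Compute $f_\ell$ of the counts reversibly and copy the value to an output register. Then run the computation and the counters backwards.
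\item Measure the output register to obtain $\hat w_\ell$.
\item Retire the $T_\ell$ modes selected by $\phi_\ell(\hat w_\ell)$. Pass the other $d_{\ell+1}$ active modes through the interferometer $\Ubf_\ell^\dagger$.
\item If $\ell<L$, increase $\ell$ by one and go to step 2. Otherwise output $(\hat w_1,\ldots,\hat w_L)$.
\end{enumerate}

Step 4 is the projection step of SequOMP. The reversal in step 2 is essential. Most of the counted modes are not holes, and their phases carry the later stages. Reading the counts would destroy those phases. SHP reads only $\hat w_\ell$, which is nearly deterministic given the codeword, so the state is barely disturbed.

Every step commutes with the total photon number. An unknown phase shift common to all $n$ modes therefore has no effect on the output.

\subsection{SHP Performance}

Let $\bar P_u$ be the law of $\min(k,K)$ when $k\sim P_u$. We associate with stage $\ell$ a classical channel $W_\ell$. Its input is $h\in\F_2^q$. Its output is a list of independent counts $(k_a)_{a\in\F_2^q}$ with
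\[
 k_h\sim\bar P_N,\qquad k_a\sim\bar P_{N+s_\ell}\quad(a\neq h).
\]
Write $I(W_\ell)$ for its mutual information under a uniform input, and define
\begin{align}
 D(s)&=g(N+s)-g(N)-s\,g'(N+s),\label{eq:D}\\
 r_\ell&=D(s_\ell)-2s_\ell/M.\label{eq:r}
\end{align}
The quantity $D(s)$ is the relative entropy of $P_N$ with respect to $P_{N+s}$. It is the information carried by one hole when $M$ is large.

\begin{theorem}\label{thm:main}
Let the stage codes $(\phi_\ell,f_\ell)$ be deterministic, or random and independent of the unitaries. Let $\delta_\ell$ be the error probability of stage code $\ell$ on $T_\ell$ independent uses of $W_\ell$, averaged over the message and the code.
\begin{itemize}
\item[(a)] Averaged over the unitaries and the stage codes, SHP satisfies
\[
 \Exp\,\Perr \ \leq \ 2\Bigl(2\sum_{\ell=1}^L\delta_\ell\Bigr)^{1/2}.
\]
\item[(b)] We have $I(W_\ell)\geq r_\ell$ for every $\ell$, and
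\begin{equation}\label{eq:sumrate}
 \frac1n\sum_{\ell=1}^L T_\ell r_\ell \ \geq \ C-\frac{6(1+S)\log M}{M}.
\end{equation}
\end{itemize}
\end{theorem}
\begin{IEEEproof}
See Appendices~\ref{app:outline}--\ref{app:rate}.
\end{IEEEproof}

The theorem reduces the quantum problem to coding for $L$ classical channels. We now give two choices of stage codes.

\subsection{Channels with Thermal Noise}

Polar stage codes work at every noise level.

\begin{theorem}\label{thm:thermal}
For each integer $\nu\geq1$ there is a constant $c_\nu$ such that the following holds. For all $S>0$, $N\geq0$ and $n\geq2$, there is a code with
\[
 R \ \geq \ C-c_\nu(1+S)\,n^{-1/6}\log n
\]
for which SHP has $\Perr\leq n^{-\nu}$. The receiver uses $O(n^{13/6}\log n)$ beam splitters and phase shifters, $O(n^{7/6})$ counters, and has polynomial size. Encoding takes polynomial time. A randomized algorithm with polynomial expected running time outputs such a code and receiver with probability at least $1-n^{-\nu}$.
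\end{theorem}
\begin{IEEEproof}
See Appendices~\ref{app:polar} and~\ref{app:finish}.
\end{IEEEproof}

Taking $n$ of order $\epsilon^{-6}\log^6(1/\epsilon)$ shows that SHP attains capacity efficiently on every channel of the form (\ref{eq:model}). Randomness is used only to construct the code, and none is shared during transmission.

\subsection{The Pure-Loss Channel}

When $N=0$, a hole never contains a photon. A single count can then rule out a candidate, and a tree search works at rates very close to $I(W_\ell)$.

\begin{theorem}\label{thm:pure}
For $N=0$, the conclusions of Theorem~\ref{thm:thermal} hold with
\[
 R \ \geq \ g(S)-c_\nu(1+S)\,n^{-1/2}\log^{3/2}n
\]
and with a receiver that uses $O(n^{5/2}\log^{1/2}n)$ beam splitters and phase shifters and $O(n^{3/2})$ counters of cutoff $K=1$.
\end{theorem}
\begin{IEEEproof}
See Appendices~\ref{app:tree} and~\ref{app:finish}.
\end{IEEEproof}

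The power of $n$ cannot be improved. This follows from a dimension count of the kind used by Wilde and Winter \cite{WildeWinter}, which we include for completeness. See \cite{WRG} for second-order rates with unrestricted receivers.

\begin{proposition}\label{prop:conv}
Fix $S>0$ and $N=0$. For large $n$, any code that is decoded with $\Perr\leq0.1$ by any quantum measurement satisfies
\[
 R \ \leq \ g(S)-g'(S)\sqrt{S/n}+8/n .
\]
\end{proposition}
\begin{IEEEproof}
See Appendix~\ref{app:conv}.
\end{IEEEproof}

\section{Numerical Illustration}\label{sec:num}

It is instructive to see where along the power profile the rate is collected. Let $N=0$ and $S=1$, so that $C\approx1.39$ nats. Heterodyne and homodyne detection give $0.69$ and $0.80$.

Consider the stages completed by the time a fraction $\lambda$ of the modes remains active. By (\ref{eq:tele}) below, as $M\to\infty$ they carry at least $g(1)-\lambda g(1/\lambda)$ nats per mode. Evaluating this expression gives
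\begin{center}
\begin{tabular}{c|ccccc}
$\lambda$ & $1/2$ & $1/4$ & $1/8$ & $1/16$ & $1/64$\\ \hline
rate & $0.43$ & $0.76$ & $0.99$ & $1.15$ & $1.31$
\end{tabular}
\end{center}
Holes are sparse within each stage, but nearly every mode must eventually become one. These values are limits of the bound and are not finite-length simulations.

\section{Conclusions}\label{sec:concl}

Sequential support detection turns an optical channel with noncommuting outputs into a chain of classical photon-counting channels, with asymptotically no loss of rate. This gives receivers of polynomial size that attain the Holevo capacity at every energy and noise level. For pure loss, the block length is also optimal up to a logarithmic factor. We have not shown that the exponent $1/6$ for thermal noise is optimal, and we do not expect it to be. A deterministic choice of the interferometers also remains open.

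\appendix[Proofs]

\subsection{Proof Outline}\label{app:outline}

The stages of SHP are dependent in two ways. Each interferometer depends on the earlier decisions, and each measurement disturbs the state. As in \cite{FRG}, we remove the first dependence by following the run in which all decisions are correct.

Fix the code and the message. Let $Q_\ell$ be the projection onto the span of those photon-number states whose truncated counts in the first $T_\ell M$ modes are mapped by $f_\ell$ to the true $w_\ell$. Step 2 of SHP returns every work register to zero. Hence, when step 3 yields $w_\ell$, the operator applied to the modes is exactly $Q_\ell$.

Let $\Rbf_\ell$ be the $n\times n$ unitary applied in step 4 when $\hat w_\ell=w_\ell$. It moves the true holes to positions $d_{\ell+1}+1,\ldots,d_\ell$, keeps the other active modes in order, and applies $\Ubf_\ell^\dagger$ to the first $d_{\ell+1}$ positions. Put $\Vbf_1=I$ and $\Vbf_{\ell+1}=\Rbf_\ell\Vbf_\ell$. Induction on (\ref{eq:enc}) gives $\Vbf_\ell\xbf=(\vbf_\ell,0)$. Define the \emph{true projections}
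\[
 \Pi_\ell \ = \ \Gamma(\Vbf_\ell)^\dagger Q_\ell\,\Gamma(\Vbf_\ell).
\]
Since
\[
 Q_L\Gamma(\Rbf_{L-1})\cdots Q_2\Gamma(\Rbf_1)Q_1=\Gamma(\Vbf_L)\,\Pi_L\cdots\Pi_1,
\]
the probability that SHP outputs this message is
\begin{equation}\label{eq:succ}
 \tr\bigl(\Pi_L\cdots\Pi_1\,\rho_N(\xbf)\,\Pi_1\cdots\Pi_L\bigr).
\end{equation}
By (\ref{eq:cov}), the number
\begin{equation}\label{eq:eps}
 \varepsilon_\ell \ = \ \tr\bigl((I-\Pi_\ell)\rho_N(\xbf)\bigr)
\end{equation}
is the probability that $f_\ell$ errs on counts drawn from the undisturbed state $\rho_N(\vbf_\ell)$.

Appendix~\ref{app:lemmas} gives one lemma that bounds the disturbance and another that compares these counts with the output of $W_\ell$. Appendices~\ref{app:err} and~\ref{app:rate} then prove the two parts of Theorem~\ref{thm:main}.

\subsection{Projections and Spherical Random Vectors}\label{app:lemmas}

\begin{lemma}[Sen \cite{Sen}]\label{lem:sen}
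For any state $\rho$ and orthogonal projections $\Pi_1,\ldots,\Pi_L$,
\begin{multline*}
 1-\tr(\Pi_L\cdots\Pi_1\rho\,\Pi_1\cdots\Pi_L)\\
 \leq \ 2\Bigl(\sum_\ell\tr\bigl((I-\Pi_\ell)\rho\bigr)\Bigr)^{1/2}.
\end{multline*}
\end{lemma}
\begin{IEEEproof}
Let $\psi_0=\psi$ be a unit vector and $\psi_\ell=\Pi_\ell\psi_{\ell-1}$. The two terms in
\[
 \psi-\psi_\ell=(I-\Pi_\ell)\psi+\Pi_\ell(\psi-\psi_{\ell-1})
\]
are orthogonal, so $\|\psi-\psi_L\|^2\leq\sum_\ell\|(I-\Pi_\ell)\psi\|^2$. Also $1-\|\psi_L\|^2\leq2\|\psi-\psi_L\|$. This proves the claim for pure states. For general $\rho$, average over a spectral decomposition and use the concavity of the square root.
\end{IEEEproof}

The next lemma is a complex version of an estimate in \cite{DF}.

\begin{lemma}\label{lem:sphere}
Let $\vbf$ be uniform on the sphere of radius $\sqrt{ds}$ in $\C^d$, and let $1\leq m\leq d-2$. The density of the first $m$ entries of $\vbf$ is everywhere at most $\sqrt{d/(d-m-1)}$ times the density of $\mathcal{CN}(0,sI_m)$.
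\end{lemma}
\begin{IEEEproof}
Put $j=d-m-1$. The variables $|v_i|^2/(ds)$ are uniform on the simplex, and the phases are independent and uniform. At a point of squared norm $uds$, with $0\leq u\leq1$, the two densities are therefore
\[
 \frac{(d-1)!}{j!\,(\pi ds)^m}(1-u)^j
 \qquad\mbox{and}\qquad \frac{e^{-du}}{(\pi s)^m}.
\]
The first vanishes for $u>1$. Their ratio is largest at $1-u=j/d$, where it equals
\[
 \frac{d!\,e^d\,d^{-d}}{j!\,e^j\,j^{-j}} \ \leq \ \sqrt{d/j}.
\]
The inequality holds because the Stirling sequence $i!\,e^i\,i^{-i-1/2}$ is decreasing.
\end{IEEEproof}

\subsection{Error Probability}\label{app:err}

Fix $\ell$. Condition on the message, the stage codes, and all unitaries other than $\Ubf_\ell$. This fixes $\hbf_\ell$, $f_\ell$ and $\vbf_{\ell+1}$. The vector $\Ubf_\ell\vbf_{\ell+1}$ is then uniform on the sphere of radius $\sqrt{d_{\ell+1}s_\ell}$.

The counted entries of $\vbf_\ell$ are the $T_\ell$ holes and the first $m=T_\ell(M-1)$ entries of this vector. By (\ref{eq:T}) and $d_\ell\geq n/M\geq4$,
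\[
 d_{\ell+1}-m-1=d_\ell-T_\ell M-1\geq d_\ell/2-1\geq d_\ell/4 .
\]
So Lemma~\ref{lem:sphere} applies with a factor of at most 2.

The number $\varepsilon_\ell$ is a nonnegative function of these $m$ entries. Its conditional mean is thus at most twice the mean it would have if they were i.i.d.\ $\mathcal{CN}(0,s_\ell)$. In that case, the amplitudes including noise are independent, with law $\mathcal{CN}(0,N)$ at the holes and $\mathcal{CN}(0,N+s_\ell)$ elsewhere. By (\ref{eq:geo}), the truncated counts are then exactly the output of $T_\ell$ independent uses of $W_\ell$ with input $\hbf_\ell$. Removing the conditioning gives
\begin{equation}\label{eq:epsbound}
 \Exp\,\varepsilon_\ell \ \leq \ 2\delta_\ell .
\end{equation}
By (\ref{eq:succ}), Lemma~\ref{lem:sen} and Jensen's inequality,
\begin{equation}\label{eq:total}
 \Exp\,\Perr \ \leq \ 2\Bigl(\sum_\ell\Exp\,\varepsilon_\ell\Bigr)^{1/2}.
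\end{equation}
Together these prove Theorem~\ref{thm:main}(a).

\subsection{Rate}\label{app:rate}

We first treat one stage and write $s=s_\ell$. From (\ref{eq:geo}), the relative entropy of $P_N$ with respect to $P_{N+s}$ is
\[
 -g(N)+\log(1+N+s)+N g'(N+s),
\]
where $g'(u)=\log(1+1/u)$. This equals $D(s)$ because $g(u)=\log(1+u)+ug'(u)$. Moreover,
\[
 \frac{P_N(k)}{P_{N+s}(k)}\leq\frac{1+N+s}{1+N}\leq1+s
\]
for all $k$. Hence $D(s)\leq s$, and the truncated likelihood ratio $\Lambda=\bar P_N/\bar P_{N+s}$ is also at most $1+s$.

Geometric laws are memoryless: given $k\geq K$, the excess $k-K$ has the original law. The chain rule for relative entropy and (\ref{eq:K}) therefore give
\[
 \Exp\log\Lambda(k_h)=\Bigl(1-\Bigl(\frac{N}{1+N}\Bigr)^{K}\Bigr)D(s)\geq D(s)-\frac sM .
\]
The likelihood of input $a$ is proportional to $\Lambda(k_a)$, so
\[
 I(W_\ell)=\Exp\log\Lambda(k_h)-\Exp\log\Bigl(\frac1M\sum_a\Lambda(k_a)\Bigr).
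\]
We have $\Exp\Lambda(k_a)=1$ for $a\neq h$, and $\Lambda(k_h)\leq1+s$. By Jensen's inequality, the subtracted term is at most $\log(1+s/M)\leq s/M$. Thus $I(W_\ell)\geq r_\ell$.

We now sum over the stages. For real $d>0$, let
\[
 F(d) \ = \ d\,\bigl[g(N+nS/d)-g(N)\bigr].
\]
This is the capacity of $d$ modes that share all the signal energy, and $F(n)=nC$. Differentiating gives the identity on which the construction rests:
\[
 F'(d) \ = \ D(nS/d).
\]
The function $D$ is nonnegative, and it is increasing since $D'(s)=-sg''(N+s)>0$. By (\ref{eq:profile}),
\begin{equation}\label{eq:tele}
 T_\ell D(s_\ell)\geq\int_{d_{\ell+1}}^{d_\ell}\!F'(y)\,dy=F(d_\ell)-F(d_{\ell+1}).
\end{equation}
Summing, and using $d_{L+1}<n/M$,
\[
 \sum_\ell T_\ell D(s_\ell) \ \geq \ nC-F(n/M).
\]
Since $g$ is concave, $g(0)=0$ and $g(u)\leq1+\log(1+u)$,
\[
 \frac{F(n/M)}{n}\leq\frac{g(MS)}{M}\leq\frac{1+S+\log M}{M}.
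\]

It remains to sum the correction in (\ref{eq:r}). From (\ref{eq:T}), $d_{\ell+1}\geq\frac34d_\ell$. Therefore
\[
 \sum_\ell\frac{T_\ell}{d_{\ell+1}}\leq\frac43\sum_\ell\log\frac{d_\ell}{d_{\ell+1}}\leq\frac43\log\frac{4M}{3}\leq2\log M,
\]
and so
\[
 \frac1n\sum_\ell\frac{2T_\ell s_\ell}{M} \ \leq \ \frac{4S\log M}{M}.
\]
The two losses total at most $(1+S)(1+4\log M)/M$. As $1\leq2\log M$, this proves (\ref{eq:sumrate}) and completes the proof of Theorem~\ref{thm:main}.

\subsection{Polar Stage Codes}\label{app:polar}

In proving Theorems~\ref{thm:thermal} and~\ref{thm:pure} we may assume $n\geq2^{24}$. Indeed, $C\leq1+S$, so for smaller $n$ a code with one codeword suffices if $c_\nu$ is large. Set
\[
 \delta \ = \ n^{-4\nu-3}.
\]
For each theorem we construct stage codes of the required rate, with polynomial-time encoders and decoders, such that
\begin{equation}\label{eq:goal}
 \sum_\ell\delta_\ell \ \leq \ 3n^2\delta .
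\end{equation}

We recall the facts we need about polar codes. Let $W$ be a binary-input symmetric channel with capacity $I$ bits, and let $T\geq2$ be a power of two. The polar transform is an invertible linear map on $\F_2^T$. Apply it to a uniform vector $u$ and send the result over $W$. The $i$th synthetic channel has input $u_i$, and its output consists of the $T$ channel outputs and $u_1,\ldots,u_{i-1}$. Let $I_i$, $Z_i$ and $e_i$ be its capacity in bits, its Bhattacharyya parameter and its maximum-likelihood error probability.

Ar{\i}kan \cite{Arikan} shows that
\[
 \textstyle\sum_iI_i=TI,\qquad I_i^2+Z_i^2\leq1,\qquad e_i\leq Z_i .
\]
If the bits outside a set $\mathcal A$ are frozen to known uniform values, successive cancellation decoding uses $O(T\log T)$ arithmetic operations and errs with average probability at most $\sum_{i\in\mathcal A}e_i$.

Mondelli, Hassani and Urbanke \cite[Lemma~6, with the function constructed for Thm.~2]{MHU} show the following. For each $\alpha\in(0,1)$ there is a constant $\kappa_\alpha$, independent of $W$ and $T$, with
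\begin{equation}\label{eq:mhu}
 \frac1T\sum_i\bigl(Z_i(1-Z_i)\bigr)^\alpha \ \leq \ \kappa_\alpha T^{-0.21}.
\end{equation}
Their result allows any exponent below $1/4.714$. The next consequence is noted in \cite[Remark~4]{MHU}.

\begin{lemma}\label{lem:polar}
For each $a\geq1$ there is a constant $\kappa'_a$ such that at least $TI-\kappa'_aT^{4/5}$ indices have $Z_i\leq T^{-a}$.
\end{lemma}
\begin{IEEEproof}
Take $\alpha=0.01/a$. An index with $T^{-a}<Z_i<1-T^{-a}$ has $Z_i(1-Z_i)\geq T^{-a}/2$. By (\ref{eq:mhu}) there are at most $2\kappa_\alpha T^{4/5}$ such indices. An index with $Z_i\geq1-T^{-a}$ has $I_i\leq\sqrt{2/T}$. The claim follows from $\sum_iI_i=TI$ and $I_i\leq1$.
\end{IEEEproof}

Let $M$ be the power of two in $[n^{1/6},2n^{1/6})$. Then $T_\ell>n/(4M^2)\geq n^{1/2}$. With $a=8\nu+6$ we have $T_\ell^{-a}\leq\delta$.

For $b=1,\ldots,q$, let $W_{\ell,b}$ be the channel whose input is bit $b$ of a uniform $h$, and whose output is the output of $W_\ell$ together with bits $1,\ldots,b-1$ of $h$. It is symmetric, because flipping bit $b$ in the labels of the $M$ counts exchanges the two output laws. By the chain rule, the capacities of these $q$ channels sum to $I(W_\ell)$.

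We generate bit $b$ of the $T_\ell$ hole labels by a polar code for $W_{\ell,b}$ with uniformly random frozen bits. Averaged over the message and the frozen bits, the $q$ codewords are independent and uniform. So each code sees independent uses of its channel when it is given the true earlier codewords. The decoder $f_\ell$ runs successive cancellation for $b=1,\ldots,q$ in turn. By considering the first wrong decision, $\delta_\ell$ is at most the sum of $e_i$ over all information bits of the stage.

To choose the information bits, estimate each $e_i$ from $O(\delta^{-2}\log n)$ simulated trials, and select the index if the estimate is at most $2\delta$. There are at most $qn\leq n^2$ indices in all. By Hoeffding's inequality, with probability at least $1-n^{-\nu}/2$ every estimate is within $\delta$ of the truth. We condition on this event. Every selected index then has $e_i\leq3\delta$, which gives (\ref{eq:goal}).

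Also, every index with $Z_i\leq\delta$ is selected. By Lemma~\ref{lem:polar} and Theorem~\ref{thm:main}(b),
\[
 B_\ell\log2 \ \geq \ T_\ell r_\ell-\kappa'_aT_\ell^{4/5}\log M .
\]
From (\ref{eq:T}), $T_\ell^{4/5}\leq T_\ell(4M/d_\ell)^{1/5}$. Hence
\[
 \sum_\ell T_\ell^{4/5}\leq(4M)^{1/5}\int_0^ny^{-1/5}dy\leq2n(M/n)^{1/5}.
\]
With (\ref{eq:sumrate}), this yields
\[
 C-R \ \leq \ \Bigl(\frac{6(1+S)}{M}+2\kappa'_a\Bigl(\frac Mn\Bigr)^{1/5}\Bigr)\log M,
\]
which is the rate claimed in Theorem~\ref{thm:thermal}.

The transition probabilities of $W_{\ell,b}$ are rational, with a common denominator of $O(MK\log n)$ bits. The likelihoods in successive cancellation are sums of products of at most $T_\ell$ of them, scaled by powers of two, so they have polynomially many bits. Thus $f_\ell$ is computed exactly in polynomial time. The simulated trials take polynomial expected time.

\subsection{Tree Stage Codes}\label{app:tree}

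Now let $N=0$, and let $M$ be the power of two in $[\sqrt{n/\log n},\,2\sqrt{n/\log n})$. Then $2M^2\leq n$. Fix a stage and omit its index.

The positions with count zero in section $t$ form a set $h_t+\mathcal Z_t$. Here $\mathcal Z_t\subseteq\F_2^q$ contains 0, and it contains each other element independently with probability $1/(1+s)$. The sets $\mathcal Z_t$ are independent of one another, of the message and of the code. Define
\[
 \beta=\frac{\Exp|\mathcal Z_t|}{M}=\frac{1+s/M}{1+s},
 \qquad \gamma=\log_2(1/\beta)\in(0,q].
\]
For $N=0$ we have $D(s)=\log(1+s)$, so $\gamma\log2\geq r$. The stage carries
\[
 B=\max\bigl\{0,\ \lfloor T\gamma-\log_2(2T/\delta)\rfloor\bigr\}
\]
bits. If $B=0$ it cannot err, so assume $B>0$.

Put $b_t=\min(\lfloor t\gamma\rfloor,B)$, so that $b_0=0$ and $b_T=B$. Let $w^{(t)}$ denote the first $b_t$ bits of $w$. The encoder sets
\[
 h_t=\Abf_tw^{(t)},\qquad t=1,\ldots,T,
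\]
where the $\Abf_t\in\F_2^{q\times b_t}$ are independent and uniform. A prefix of length $b_t$ \emph{survives} to depth $t$ if the $t$ holes it predicts all have count zero. The true prefix always survives.

Consider a wrong prefix $\tilde w$ at depth $t$, and let $\tau$ be the first depth with $\tilde w^{(\tau)}\neq w^{(\tau)}$. For $\tau\leq j\leq t$, the vectors $\Abf_j(\tilde w^{(j)}-w^{(j)})$ are independent and uniform. So $\tilde w$ survives with probability $\beta^{t-\tau+1}$. For a given $\tau$ there are at most $2^{b_t-b_{\tau-1}}$ such prefixes. If there are any, then $b_{\tau-1}<B$, and hence $b_{\tau-1}>(\tau-1)\gamma-1$. The number $X_t$ of wrong survivors at depth $t$ therefore satisfies
\[
 \Exp X_t\leq\sum_{\tau=1}^t2^{\,b_t-(\tau-1)\gamma+1-(t-\tau+1)\gamma}=2t\,2^{\,b_t-t\gamma}.
\]
In particular, $\Exp X_t\leq2T$ for every $t$, and $\Exp X_T\leq\delta$.

The decoder lists the survivors depth by depth. It outputs the final survivor if there is exactly one. It outputs a default value if there are several, or if the list ever has more than $1+2T^2/\delta$ entries. Each prefix has at most $2^{\lceil\gamma\rceil}\leq M$ extensions, so the worst-case running time is polynomial. By Markov's inequality, the list overflows with probability at most $\delta$, and $X_T\geq1$ with probability at most $\delta$. Hence $\delta_\ell\leq2\delta$, and (\ref{eq:goal}) follows from $L\leq n$.

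Finally, $B_\ell\log2\geq T_\ell r_\ell-\log(4n/\delta)$. By (\ref{eq:L}) and (\ref{eq:sumrate}),
\[
 C-R\leq\frac{6(1+S)\log M}{M}+\frac{4M\log M+1}{n}\log\frac{4n}{\delta}.
\]
With our choice of $M$, this is the rate claimed in Theorem~\ref{thm:pure}.

\subsection{Precision and Size}\label{app:finish}

We now complete the proofs of Theorems~\ref{thm:thermal} and~\ref{thm:pure}. A Haar unitary can be generated by drawing the angles of an interferometer independently from elementary densities \cite{Russell}. Round the angles so that each $\Ubf_\ell$ is replaced by a unitary within $\eta$ of it in operator norm, where $L^2\eta\sqrt{nS}\leq n^2\delta$. This requires $O(\log n)$ bits per angle. The encoder and the receiver use the same rounded unitaries, so Appendix~\ref{app:outline} and (\ref{eq:total}) still apply.

Rounding moves each $\vbf_\ell$ by at most $L\eta\sqrt{nS}$. The trace distance between $|\vbf\rangle$ and $|\tilde\vbf\rangle$ is
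\[
 \bigl(1-e^{-\|\vbf-\tilde\vbf\|^2}\bigr)^{1/2}\leq\|\vbf-\tilde\vbf\|.
\]
By convexity, the same bound holds for $\rho_N(\vbf)$ and $\rho_N(\tilde\vbf)$. So $\sum_\ell\varepsilon_\ell$ grows by at most $n^2\delta$. From (\ref{eq:epsbound}), (\ref{eq:total}) and (\ref{eq:goal}),
\[
 \Exp\,\Perr \ \leq \ 2\sqrt{7n^2\delta} \ \leq \ n^{-2\nu}/2 .
\]
By Markov's inequality, the sampled code has $\Perr\leq n^{-\nu}$ except with probability $n^{-\nu}/2$. Including the estimation step of Appendix~\ref{app:polar}, the construction fails with probability at most $n^{-\nu}$.

Each stage uses $O(n^2)$ beam splitters and phase shifters, for a total of $O(n^2M\log M)$ by (\ref{eq:L}). The number of counters is $2\sum_\ell T_\ell M\leq2nM$. Substituting the two values of $M$ gives the stated counts. Each $f_\ell$ is computable in polynomial time, so it has a reversible circuit of polynomial size that can be generated in polynomial time \cite{Bennett}. Encoding consists of the stage encoders and the $L$ linear maps in (\ref{eq:enc}). This proves both theorems.

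\subsection{Proof of Proposition~\ref{prop:conv}}\label{app:conv}

Let $\Pi$ project onto the states with at most $k_0=\lfloor nS-\sqrt{nS}\rfloor$ photons in total. The thermal state maximizes entropy at a given mean photon number. Applying this to $\Pi/\tr\Pi$ and using the concavity of $g$,
\[
 \log\tr\Pi\leq ng(k_0/n)\leq ng(S)-g'(S)\sqrt{nS}.
\]
The total photon number in a codeword state $\psi_w$ is Poisson with mean at most $nS$. By the central limit theorem, $\|\Pi\psi_w\|^2\geq0.15$ for all $w$ when $n$ is large.

Let $\{E_w\}$ be the decoding measurement. Then
\[
 \|E_w^{1/2}\psi_w\|\leq\bigl(\tr(\Pi E_w\Pi)\bigr)^{1/2}+\sqrt{0.85}.
\]
Taking the root mean square over the $e^{nR}$ messages,
\[
 \sqrt{0.9} \ \leq \ \bigl(e^{-nR}\tr\Pi\bigr)^{1/2}+\sqrt{0.85}.
\]
Since $(\sqrt{0.9}-\sqrt{0.85})^2>e^{-8}$, we obtain $nR\leq\log\tr\Pi+8$, as claimed.

\begin{thebibliography}{99}

\bibitem{GiovannettiPure}
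V.~Giovannetti, S.~Guha, S.~Lloyd, L.~Maccone, J.~H. Shapiro, and H.~P. Yuen, ``Classical capacity of the lossy bosonic channel: The exact solution,'' \emph{Phys. Rev. Lett.}, vol.~92, 027902, 2004.

\bibitem{GiovannettiThermal}
V.~Giovannetti, R.~Garc\'{\i}a-Patr\'on, N.~J. Cerf, and A.~S. Holevo, ``Ultimate classical communication rates of quantum optical channels,'' \emph{Nature Photonics}, vol.~8, pp. 796--800, 2014.

\bibitem{Guha}
S.~Guha, ``Structured optical receivers to attain superadditive capacity and the Holevo limit,'' \emph{Phys. Rev. Lett.}, vol.~106, 240502, 2011.

\bibitem{WGTL}
M.~M. Wilde, S.~Guha, S.-H. Tan, and S.~Lloyd, ``Explicit capacity-achieving receivers for optical communication and quantum reading,'' in \emph{Proc. IEEE ISIT}, 2012; arXiv:1202.0518.

\bibitem{LRS}
F.~Lacerda, J.~M. Renes, and V.~B. Scholz, ``Coherent-state constellations and polar codes for thermal Gaussian channels,'' \emph{Phys. Rev. A}, vol.~95, 062343, 2017; arXiv:1603.05970.

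\bibitem{FRG}
A.~K. Fletcher, S.~Rangan, and V.~K. Goyal, ``Ranked sparse signal support detection,'' \emph{IEEE Trans. Signal Process.}, vol.~60, no.~11, 2012; arXiv preprint, Oct. 2011.

\bibitem{JosephBarron}
A.~Joseph and A.~R. Barron, ``Fast sparse superposition codes have near exponential error probability for $R<C$,'' \emph{IEEE Trans. Inform. Theory}, vol.~60, no.~2, pp. 919--942, 2014.

\bibitem{GLM}
V.~Giovannetti, S.~Lloyd, and L.~Maccone, ``Achieving the Holevo bound via sequential measurements,'' \emph{Phys. Rev. A}, vol.~85, 012302, 2012.

\bibitem{Sen}
P.~Sen, ``Achieving the Han--Kobayashi inner bound for the quantum interference channel by sequential decoding,'' arXiv:1109.0802, 2011.

\bibitem{RDR}
J.~M. Renes, F.~Dupuis, and R.~Renner, ``Efficient polar coding of quantum information,'' \emph{Phys. Rev. Lett.}, vol.~109, 050504, 2012.

\bibitem{Imai}
H.~Imai and S.~Hirakawa, ``A new multilevel coding method using error-correcting codes,'' \emph{IEEE Trans. Inform. Theory}, vol.~23, no.~3, pp. 371--377, 1977.

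\bibitem{Arikan}
E.~Ar{\i}kan, ``Channel polarization: A method for constructing capacity-achieving codes for symmetric binary-input memoryless channels,'' \emph{IEEE Trans. Inform. Theory}, vol.~55, no.~7, pp. 3051--3073, 2009.

\bibitem{ACN}
V.~K. Amalladinne, J.-F. Chamberland, and K.~R. Narayanan, ``A coded compressed sensing scheme for unsourced multiple access,'' \emph{IEEE Trans. Inform. Theory}, vol.~66, no.~10, pp. 6509--6533, 2020.

\bibitem{DF}
P.~Diaconis and D.~Freedman, ``A dozen de Finetti-style results in search of a theory,'' \emph{Ann. Inst. H. Poincar\'e Probab. Statist.}, vol.~23, pp. 397--423, 1987.

\bibitem{MPPR}
A.~Mandal, C.~Piveteau, H.~D. Pfister, and J.~M. Renes, ``Efficient capacity-achieving entanglement generation with application to pure-loss bosonic channels,'' arXiv:2610.03674, 2026.

\bibitem{OPJ}
D.~K.~L. Oi, V.~Poto\v{c}ek, and J.~Jeffers, ``Nondemolition measurement of the vacuum state or its complement,'' \emph{Phys. Rev. Lett.}, vol.~110, 210504, 2013.

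\bibitem{Reck}
M.~Reck, A.~Zeilinger, H.~J. Bernstein, and P.~Bertani, ``Experimental realization of any discrete unitary operator,'' \emph{Phys. Rev. Lett.}, vol.~73, pp. 58--61, 1994.

\bibitem{TakeokaGuha}
M.~Takeoka and S.~Guha, ``Capacity of optical communication in loss and noise with general quantum Gaussian receivers,'' \emph{Phys. Rev. A}, vol.~89, 042309, 2014.

\bibitem{Renes}
J.~M. Renes, ``Belief propagation decoding of quantum channels by passing quantum messages,'' \emph{New J. Phys.}, vol.~19, 072001, 2017.

\bibitem{PiveteauRenes}
C.~Piveteau and J.~M. Renes, ``Efficient and optimal quantum state discrimination via quantum belief propagation,'' arXiv:2509.19441, 2025.

\bibitem{MandalPfister}
A.~Mandal and H.~D. Pfister, ``Belief propagation with quantum messages for symmetric $q$-ary pure-state channels,'' arXiv:2601.21330, 2026.

\bibitem{RMG}
M.~Rosati, A.~Mari, and V.~Giovannetti, ``Capacity of coherent-state adaptive decoders with interferometry and single-mode detectors,'' \emph{Phys. Rev. A}, vol.~96, 012317, 2017.

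\bibitem{GuhaWilde}
S.~Guha and M.~M. Wilde, ``Polar coding to achieve the Holevo capacity of a pure-loss optical channel,'' in \emph{Proc. IEEE ISIT}, 2012; arXiv:1202.0533.

\bibitem{WildeWinter}
M.~M. Wilde and A.~Winter, ``Strong converse for the classical capacity of the pure-loss bosonic channel,'' \emph{Probl. Inform. Transm.}, vol.~50, no.~2, pp. 117--132, 2014.

\bibitem{WRG}
M.~M. Wilde, J.~M. Renes, and S.~Guha, ``Second-order coding rates for pure-loss bosonic channels,'' \emph{Quantum Inform. Process.}, vol.~15, pp. 1289--1308, 2016.

\bibitem{MHU}
M.~Mondelli, S.~H. Hassani, and R.~Urbanke, ``Unified scaling of polar codes: Error exponent, scaling exponent, moderate deviations, and error floors,'' \emph{IEEE Trans. Inform. Theory}, vol.~62, no.~12, pp. 6698--6712, 2016; numbering as in arXiv:1501.02444.

\bibitem{Russell}
N.~J. Russell, L.~Chakhmakhchyan, J.~L. O'Brien, and A.~Laing, ``Direct dialling of Haar random unitary matrices,'' \emph{New J. Phys.}, vol.~19, 033007, 2017.

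\bibitem{Bennett}
C.~H. Bennett, ``Logical reversibility of computation,'' \emph{IBM J. Res. Develop.}, vol.~17, no.~6, pp. 525--532, 1973.

\end{thebibliography}

\end{document}
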